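# Pseudoeffective Cycles on Powers of Abelian Varieties and Complex Multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complex abelian varieties $A$ on whose powers every strongly positive algebraic class is pseudoeffective. They are exactly those isogenous to a power of an elliptic curve with complex multiplication. For every other $A$ the two cones differ on $A^{24}$, in every dimension other than those of points, curves, divisors and the whole variety.

One class suffices for all $A$ at once. We construct a rational polynomial in divisor classes which is constant over the Siegel space and strictly strongly positive at every point of it. It has an effective multiple at the countably many points just described, and it is pseudoeffective at no other point. In particular, there is a fixed class in $H_4(E^{12},\mathbb Q)$ that has an effective multiple if and only if the elliptic curve $E$ has complex multiplication.

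## Introduction

Let $X$ be a smooth complex projective variety. An effective cycle on $X$ defines a closed strongly positive current, and [Demailly, 1982] asked whether every such current with a rational class is a limit of effective real cycles. Counterexamples were found in [Babaee and Huh, 2017] and [Adiprasito and Babaee, 2019], but they concern the current and not its class. There remains the numerical question: is an algebraic class that contains a closed strongly positive current pseudoeffective? The answer is yes for curves and for divisors.

On an abelian variety the question compares the pseudoeffective cone with a cone defined by linear algebra. Positive classes on tori were studied in [Lawson, 1975], and the comparison was taken up in [Debarre et al., 2011]. There the two cones are shown to agree on all powers of an elliptic curve with complex multiplication, and on the square of a very general abelian surface.

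We prove the converse of the first of these results, and so answer the question for all high powers of all abelian varieties. No assumption is made on the endomorphisms or the Hodge ring, and the variety need not be general. The class that separates the cones does not depend on the complex structure, and we find exactly where in the Siegel space it is pseudoeffective. This locus is countable and dense, and the class is big at each of its points.

The proof compares the $L^2$-norms of three decomposable $2$-forms on an irreducible surface. The Cauchy–Schwarz inequality ties the first to the second. A symmetry coming from the Hodge group ties the first to the third, and this symmetry is missing only for powers of an elliptic curve with complex multiplication. Finally, the Hodge index theorem bounds the product of the second and third norms. Together these facts give a convex inequality that our class violates.

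The use of the Hodge index theorem as an obstruction to approximation by cycles is due to [Babaee and Huh, 2017]. Inequality 3.1.1(1) is of the Plücker type studied in [Huang et al., 2025]. Inequality 3.1.1(2) has the form of the partial transposition criterion of [Peres, 1996]. The shape of our class is modelled on the entangled states with positive partial transpose in [Horodecki, 1997] and [Lockhart et al., 2018]. No theorem from these five papers is used.

Section one contains the definitions and the statement of the problem. In section two we divide abelian varieties into three types according to their Hodge groups. Section three proves the inequalities, and section four constructs the class. The main result is Theorem 5.1, and its consequences are collected in 5.3.

## 1. Positive classes and the problem

Varieties are defined over $\mathbb C$. We identify homology with cohomology by Poincaré duality, and we often write $vw$ for $v\wedge w$.

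### 1.1. The cones

**1.1.1. Definitions.** Let $N_k(X)\subset H_{2k}(X,\mathbb R)$ be the span of the classes of $k$-dimensional subvarieties. The closed convex cone generated by these classes is $\operatorname{Psef}_k(X)$. Its elements are *pseudoeffective*, and its interior points are *big*. A big rational class has an effective multiple. Pseudoeffectivity is preserved by push-forward and by intersection with nef divisors.

Suppose $X$ is an abelian variety with tangent space $V$, so that cohomology classes are constant forms on $V$. A real $(p,p)$-form is *strongly positive* if it is a nonnegative combination of forms
$$i\ell_1\bar\ell_1\wedge\dots\wedge i\ell_p\bar\ell_p,\qquad \ell_j\in V^*.$$
It is *strictly* strongly positive if it lies in the interior of the cone of such forms. Powers of a Kähler form are examples.

Let $\operatorname{Strong}_k(X)$ be the cone of strongly positive classes in $N_k(X)$. By averaging over translations, these are exactly the classes in $N_k(X)$ that contain a closed strongly positive current.

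**1.1.2. Known results.** We use two facts from [Debarre et al., 2011, §1 and Thm. A].

1. For every abelian variety, $\operatorname{Psef}_k(X)\subseteq\operatorname{Strong}_k(X)$.
2. Equality holds for all $k$ if $X$ is isogenous to a power of an elliptic curve with complex multiplication.

**Problem.** *For which abelian varieties $A$ does $\operatorname{Psef}_k(A^n)=\operatorname{Strong}_k(A^n)$ hold for all $n$ and $k$?*

### 1.2. Classes of dimension two and of codimension two

We treat the two cases together. To a real class $\zeta$ of Hodge type we attach a hermitian form $H_\zeta$ on $\bigwedge^2W$, linear in the first variable, as follows.

- If $\zeta$ has dimension two, let $W=V^*$ and $H_\zeta(\omega,\omega')=\langle\zeta,\omega\wedge\bar\omega'\rangle$.
- If $\zeta$ has codimension two, let $W=V$. Choose a basis $(v_a)$ with dual basis $(z_a)$, write $\zeta=\sum\zeta_{IJ}\,z_I\wedge\bar z_J$, and put $H_\zeta(v_I,v_J)=\zeta_{IJ}$.

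In both cases $\zeta$ is strongly positive if and only if $H_\zeta$ is a sum of forms $|\ell\wedge m|^2$ with $\ell,m\in W^*$. We then write $\|\omega\|=H_\zeta(\omega,\omega)^{1/2}$.

In the same way, real classes of type $(1,1)$ in $H_2$ or $H^2$ are hermitian forms on $W$. Their exterior product, which is the Pontryagin product or the cup product, is given by
$$\begin{aligned}(P\wedge Q)(vw,v'w')={}&P(v,v')Q(w,w')+P(w,w')Q(v,v')\\&-P(v,w')Q(w,v')-P(w,v')Q(v,w').\end{aligned}\tag{1}$$
We use (1) for all sesquilinear forms. Write $\ell\,\overline{\ell'}$ for the form $(v,v')\mapsto \ell(v)\overline{\ell'(v')}$. Then
$$(\ell\,\overline{\ell'})\wedge(m\,\overline{m'})=(\ell\wedge m)\,\overline{(\ell'\wedge m')}.\tag{2}$$

## 2. Polarized abelian varieties and their powers

We describe the classes that are algebraic for every complex structure, and then the symmetries of all the algebraic classes for a given one.

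### 2.1. Invariant classes

Fix a lattice $\Lambda$ of rank $2g\ge2$ with a nondegenerate integral alternating form $\psi$. Let $\mathfrak H$ be the Siegel space of complex structures $J$ on $\Lambda_{\mathbb R}$ for which $\psi$ is a Riemann form. Put $V_J=(\Lambda_{\mathbb R},J)$ and $A_J=V_J/\Lambda$. The group $\operatorname{Sp}(\Lambda_{\mathbb R})$ acts transitively on $\mathfrak H$.

The homology and cohomology of $A_J^n$ do not depend on $J$. Call a class *invariant* if it is fixed by $\operatorname{Sp}(\Lambda_{\mathbb R})$. By the first fundamental theorem of invariant theory [Weyl, 1939], the rational invariant cohomology is generated by the classes $\psi\otimes s$, where $s$ is a rational symmetric $n\times n$ matrix. These are divisor classes for every $J$. Hence invariant classes are algebraic for every $J$.

The invariant classes in $H_2$ are the $\psi^{-1}\otimes s$. An orthonormal basis of $V_J$ identifies the space $W$ of 1.2 with $\mathbb C^g\otimes\mathbb C^n$. Then $\psi\otimes s$ and $\psi^{-1}\otimes s$ both become the hermitian form $1_g\otimes s$, up to nonzero real factors independent of $J$ and $s$.

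### 2.2. Three types of abelian varieties

**Proposition 2.2.1.** *For $A=A_J$, at least one of the following holds.*

(a) *$A$ is isogenous to a power of an elliptic curve with complex multiplication.*

(b) *There is a compact connected torus $T\subset U(V_J)$ that has at least two distinct weights on $V_J$ and fixes every algebraic class on every power of $A$.*

(c) *There is an orthonormal basis of $V_J$ with the following property. For every algebraic class $\zeta$ of dimension or codimension two on a power of $A$, the form $H_\zeta$ is a real linear combination of forms $|\ell\wedge m|^2$ in which $\ell$ and $m$ have real coefficients.*

*Proof.* Let $G\subset\operatorname{Sp}(\Lambda_{\mathbb R})$ be the Hodge group of $A$, regarded as a real algebraic group. It is connected and reductive, and it contains the circle $S$ of unit complex scalars. It fixes all algebraic classes on all powers of $A$. Its commutant is $\operatorname{End}(A)\otimes\mathbb R$, and conjugation by $J$ is a Cartan involution of $G$. For these facts see [Birkenhake and Lange, 2004, Ch. 17] and [Deligne, 1982, §3].

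Choose a maximal torus $T$ of $G$ containing $S$. It commutes with $J$ and preserves $\psi$, so it is a compact torus in $U(V_J)$. If it has two distinct weights, then (b) holds. Otherwise $T=S$, and $G$ has rank one.

If $G=S$, then $\operatorname{End}(A)\otimes\mathbb R=M_g(\mathbb C)$. Thus $\operatorname{End}(A)$ has the maximal rank $2g^2$, which is equivalent to (a).

In the remaining case $G$ is semisimple of rank one. The only weights of $S$ on $\Lambda_{\mathbb C}$ are $\pm1$, so $G_{\mathbb C}=\operatorname{SL}_2$ and $\Lambda_{\mathbb C}$ is a sum of standard representations. Since $J$ is not central, the Cartan involution is nontrivial. Hence $G=\operatorname{SL}_2(\mathbb R)$ and $\Lambda_{\mathbb R}=\mathbb R^2\otimes\mathbb R^g$, with $J$ acting on the first factor.

For any $N$, the $G$-invariant alternating forms on $\mathbb R^2\otimes\mathbb R^N$ are the forms $\det\otimes s$ with $s$ real symmetric. They correspond to the hermitian forms with real matrix. In particular $\mathbb R^g$ provides an orthonormal basis of $V_J$.

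By the first fundamental theorem for $\operatorname{SL}_2$, the $G$-invariants of degree four are spanned by products of invariants of degree two, both in homology and in cohomology. Diagonalizing the real symmetric matrices and applying 1.2(2) gives (c). ∎

## 3. Inequalities for pseudoeffective classes

We first prove two inequalities for irreducible subvarieties. One of them is not preserved by sums. We then combine them into inequalities that hold on the whole pseudoeffective cone.

### 3.1. Irreducible subvarieties

**Proposition 3.1.1.** *Let $Z$ be an irreducible subvariety of dimension two or codimension two in an abelian variety, and let $H=H_{[Z]}$. Let $v_1,\dots,v_4\in W$ be linearly independent. Then*
$$\|v_1v_2\|\,\|v_3v_4\|\le\|v_1v_3\|\,\|v_2v_4\|+\|v_1v_4\|\,\|v_2v_3\|.\tag{1}$$
*Suppose also that a compact connected torus $T\subset\operatorname{GL}(V)$ fixes $[Z]$, that $v_1,v_3$ have weight $\chi$, and that $v_2,v_4$ have weight $\chi'\ne\chi$. Then*
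$$|H(v_1v_4,v_3v_2)|\le\|v_1v_2\|\,\|v_3v_4\|.\tag{2}$$

*Proof. Step one.* Let $Z$ be irreducible of any dimension $k\ge2$, and let $\Omega$ be a product of $k-2$ forms $i\ell\wedge\bar\ell$. On constant real $(1,1)$-forms put
$$q(u,u')=\int_Z u\wedge u'\wedge\Omega.$$
We claim that $q$ is not positive definite on any plane.

On a connected compact Kähler manifold of dimension $k$, the form on real $(1,1)$-classes defined by a product of $k-2$ Kähler classes has exactly one positive eigenvalue. This is the mixed Hodge index theorem [Gromov, 1990], [Dinh and Nguyên, 2006]. On a resolution of $Z$, each factor of $\Omega$ is a limit of Kähler classes. Being positive definite on a given plane is an open condition, so the claim follows.

For holomorphic $2$-forms put
$$H_\Omega(\omega,\omega')=\int_Z\omega\wedge\bar\omega'\wedge\Omega.$$
In the next two steps we prove (1) and (2) for $H_\Omega$ and for $1$-forms $v_a$. For (2) we assume that $T$ also fixes $\Omega$.

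*Step two.* Let $u_a=iv_a\wedge\bar v_a$. Then $q(u_a,u_b)=\|v_av_b\|^2$. Denote the three products in (1) by $x,y,z$, in order. The Gram matrix of $u_1,\dots,u_4$ has zero diagonal, and its determinant is
$$-(x+y+z)(-x+y+z)(x-y+z)(x+y-z).$$
If $x>y+z$, this determinant is positive. The matrix then has an even number of positive eigenvalues. It has at least one, because its trace is zero. This contradicts step one, and (1) follows.

*Step three.* Extend $q$ complex bilinearly. Let $\tau$ be a complex $(1,1)$-form of weight $\chi/\chi'$. Since $T$ is connected, $(\chi/\chi')^2\ne1$. As $q$ is $T$-invariant, this gives $q(\tau,\tau)=0$.

Hence the real and imaginary parts of $\tau$ are orthogonal, and each has square $\frac12q(\tau,\bar\tau)$. Step one shows that $q(\tau,\bar\tau)\le0$. Thus $-q(\tau,\bar\tau')$ is a positive semidefinite hermitian form on this weight space.

For $\tau=v_1\wedge\bar v_2$ and $\tau'=v_3\wedge\bar v_4$ we have
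$$-q(\tau,\bar\tau)=\|v_1v_2\|^2,\qquad -q(\tau',\bar\tau')=\|v_3v_4\|^2,$$
$$-q(\tau,\bar\tau')=H_\Omega(v_1v_4,v_3v_2).$$
The Cauchy–Schwarz inequality gives (2).

*Conclusion of the proof.* In dimension two, take $\Omega=1$.

In codimension two, complete $v_1,\dots,v_4$ to a basis of $V$, using weight vectors in case (2). Let $(z_a)$ be the dual basis, and take $\Omega=\prod_{a>4}iz_a\wedge\bar z_a$. In case (2) this form is $T$-invariant.

For two-element subsets $I,K$ of $\{1,2,3,4\}$, with complements $I^c,K^c$, we have
$$H_\Omega(z_I,z_K)=\pm c\,H(v_{I^c},v_{K^c}).$$
Here $c>0$ is independent of $I$ and $K$, and the sign is $+$ when $I=K$. Both (1) and (2) are unchanged when each pair of indices is replaced by its complement. So they pass from $H_\Omega$ to $H$. ∎

### 3.2. Passage to the cone

**3.2.1. Means.** By a *mean* we understand a function on the strongly positive cone of the form
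$$\zeta\longmapsto\prod_j\|\omega_j\|^{r_j},\qquad r_j>0,\quad\sum_j r_j=2.$$
Each $\|\omega_j\|^2$ is linear in $\zeta$. A mean is therefore continuous and homogeneous of degree one, and it is superadditive by Hölder's inequality.

Consequently, if a linear function is bounded above by a nonnegative combination of means on all classes of irreducible subvarieties, then the same bound holds on all pseudoeffective classes.

**3.2.2. Notation.** Let $X=A^n$, and let $a_0,a_1,a_2,b_0,b_1,b_2\in W$ be linearly independent. For a strongly positive class $\zeta$ put
$$n_j=\|a_jb_j\|,\qquad M=\|a_1a_2\|\,\|b_1b_2\|+\|a_1b_2\|\,\|a_2b_1\|,$$
$$L=2\operatorname{Re}H_\zeta(a_0b_0,a_1b_1)-n_0^2-n_1^2-n_2^2.$$
In case (c) of 2.2.1, a bar over an element of $W$ denotes conjugation of its coordinates in the given basis. In that case we also put
$$e_j=\big(\|a_j\bar a_j\|\,\|b_j\bar b_j\|\big)^{1/2},\qquad M'=n_0e_2+e_0n_2+e_0e_2.$$
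Then $L$ is linear in $\zeta$, while $M$ and $M'$ are sums of means.

**Proposition 3.2.3.** *Let $\zeta$ be a pseudoeffective class of dimension two or codimension two on $A^n$.*

*If $A$ is of type* (b), *the $a_j$ have a common weight, and the $b_j$ have a different common weight, then*
$$L+2\operatorname{Re}H_\zeta(a_0b_2,a_2b_0)\le2M.\tag{1}$$
*If $A$ is of type* (c), *then*
$$L+2\operatorname{Re}H_\zeta(a_0\bar b_0,a_2\bar b_2)\le2M+2M'.\tag{2}$$

*Proof.* By 3.2.1 we may assume that $\zeta$ is the class of an irreducible subvariety. The form $H_\zeta$ is positive semidefinite, so
$$\operatorname{Re}H_\zeta(a_0b_0,a_1b_1)\le n_0n_1.$$
By 3.1.1(1) we have $n_1n_2\le M$. Therefore
$$L+2n_0n_2\le2n_1n_2-(n_0-n_1-n_2)^2\le2M.\tag{3}$$

*Type* (b). Apply 3.1.1(2) to $(a_0,b_0,a_2,b_2)$. It gives $|H_\zeta(a_0b_2,a_2b_0)|\le n_0n_2$, and (1) follows from (3).

*Type* (c). Let $\pi=\ell\wedge m$ with $\ell,m$ real. The Plücker relation for the vectors $a,b,\bar a,\bar b$ reads
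$$|\pi(a,b)|^2-|\pi(a,\bar b)|^2=\pi(a,\bar a)\,\pi(b,\bar b)=\pi(a,\bar a)\,\overline{\pi(\bar b,b)}.$$
By linearity and 2.2.1(c),
$$\|ab\|^2-\|a\bar b\|^2=H_\zeta(a\bar a,\bar bb).$$
The Cauchy–Schwarz inequality now gives $\|a_j\bar b_j\|^2\le n_j^2+e_j^2$, and so $\|a_j\bar b_j\|\le n_j+e_j$. Hence
$$|H_\zeta(a_0\bar b_0,a_2\bar b_2)|\le(n_0+e_0)(n_2+e_2)=n_0n_2+M'.$$
Together with (3), this proves (2). ∎

## 4. Construction of the class on $A^{12}$

In this section $X=A_J^{12}$, and an orthonormal basis of $V_J$ identifies $W$ with $\mathbb C^g\otimes\mathbb C^{12}$. One formula defines both a class of dimension two and a class of codimension two. We prove that they are strongly positive, and then evaluate on them the terms occurring in 3.2.3.

### 4.1. Definition of the class

Let $t_0,\dots,t_{11}$ be the coordinates on $\mathbb C^{12}$. For $j=0,1,2$ define complex linear forms
$$x_j=t_{2j}+it_{2j+1},\qquad x_j'=t_{2j}-it_{2j+1},$$
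$$y_j=t_{2j+6}+it_{2j+7},\qquad y_j'=t_{2j+6}-it_{2j+7}.$$
A further index $\mu\in\{1,\dots,g\}$ denotes the same form on the $\mu$-th copy of $\mathbb C^{12}$ in $W$. Define sesquilinear forms on $W$ by
$$P_{jl}=\sum_\mu\big(x_{j\mu}\overline{x_{l\mu}}+x'_{l\mu}\overline{x'_{j\mu}}\big),\qquad Q_{jl}=\sum_\mu\big(y_{j\mu}\overline{y_{l\mu}}+y'_{l\mu}\overline{y'_{j\mu}}\big).$$
Let $I$ be the set of the seven pairs $(j,l)\in\{0,1,2\}^2$ other than $(1,2)$ and $(2,1)$. Put
$$\begin{aligned}\Xi={}&\sum_{(j,l)\in I}P_{jj}\wedge Q_{ll}\\&+P_{01}\wedge Q_{01}+P_{10}\wedge Q_{10}+P_{02}\wedge Q_{20}+P_{20}\wedge Q_{02}\\&+2g\sum_{j=1}^2\big(P_{00}\wedge P_{jj}+Q_{00}\wedge Q_{jj}\big).\end{aligned}\tag{1}$$

The coefficient vector of $x_j'$ is conjugate to that of $x_j$. So $P_{jl}=1_g\otimes s_{jl}$, where $s_{jl}$ is a symmetric matrix over $\mathbb Z[i]$ and $s_{lj}=\overline{s_{jl}}$. The same holds for the $Q_{jl}$.

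Separating real and imaginary parts, we see that $\Xi$ is an integral combination of products $(1_g\otimes s)\wedge(1_g\otimes s')$ with $s,s'$ integral and symmetric. By 2.1 there are thus rational invariant classes $\xi$, one of dimension two and one of codimension two, such that $H_\xi=c\,\Xi$. The classes and the constants $c>0$ are independent of $J$ and of the orthonormal basis.

### 4.2. Positivity

**Proposition 4.2.1.** *Both classes $\xi$ are strongly positive for every $J$.*

*Proof.* For triples of linear forms $x=(x_0,x_1,x_2)$ and $y=(y_0,y_1,y_2)$ put
$$F(x,y)=|x_0y_0+x_1y_1|^2+|x_0y_2+x_2y_0|^2+|x_0y_1|^2+|x_1y_0|^2+|x_2y_2|^2,$$
$$F'(x,y)=|x_0y_1+x_1y_0|^2+|x_0y_0+x_2y_2|^2+|x_0y_2|^2+|x_2y_0|^2+|x_1y_1|^2.$$
Write $x_\mu$ for the triple $(x_{0\mu},x_{1\mu},x_{2\mu})$, and similarly for the other forms. Expanding by 1.2(2), the first two lines of 4.1(1) equal
$$\sum_{\mu,\nu}\Big(F(x_\mu,y_\nu)+F(x'_\mu,y'_\nu)+F'(x_\mu,y'_\nu)+F'(x'_\mu,y_\nu)\Big).\tag{1}$$

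For any linear forms $p,\tilde p,r,\tilde r$, averaging over the cube roots of unity gives
$$|pr+\tilde p\tilde r|^2+|p\tilde p|^2+|r\tilde r|^2=\frac13\sum_{\lambda^3=1}\big|(p+\lambda\tilde r)\wedge(r-\lambda^{-1}\tilde p)\big|^2.$$
Hence each of $F(x,y)$ and $F'(x,y)$ becomes strongly positive after adding
$$\sum_{j=1}^2\big(|x_0x_j|^2+|y_0y_j|^2\big).\tag{2}$$

Each of the triples $x_\mu,x'_\mu,y_\nu,y'_\nu$ occurs in exactly $2g$ of the forms $F,F'$ in (1). On the other hand, $P_{00}\wedge P_{jj}$ is a sum of squares of decomposable forms, among them $|x_{0\mu}x_{j\mu}|^2$ and $|x'_{0\mu}x'_{j\mu}|^2$ for every $\mu$. The same holds for $Q_{00}\wedge Q_{jj}$. So the third line of 4.1(1) supplies all the terms (2), and what is left of it is strongly positive. ∎

### 4.3. Values on test vectors

Let $\check x_j,\check x_j',\check y_j,\check y_j'$ be the basis of $\mathbb C^{12}$ dual to the forms in 4.1. For unit vectors $\alpha,\beta\in\mathbb C^g$ put
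$$a_j=\alpha\otimes\check x_j,\quad a'_j=\alpha\otimes\check x'_j,\quad b_j=\beta\otimes\check y_j,\quad b'_j=\beta\otimes\check y'_j.$$
The Gram matrix of these twelve vectors does not depend on $\alpha$ and $\beta$. If $\alpha$ and $\beta$ are real, then $a'_j=\bar a_j$ and $b'_j=\bar b_j$.

**Lemma 4.3.1.** *For the hermitian form $\Xi$ we have*
$$\|a_jb_j\|=1,\qquad \|a_1a_2\|=\|a_1b_2\|=\|a_ja'_j\|=0\qquad(j=0,1,2),$$
$$\Xi(a_0b_0,a_1b_1)=\Xi(a_0b_2,a_2b_0)=\Xi(a_0b'_0,a_2b'_2)=1.$$

*Proof.* The $b_j,b'_j$ lie in the kernel of every $P_{rs}$, and the $a_j,a'_j$ lie in the kernel of every $Q_{rs}$. Moreover
$$P_{rs}(a_j,a_l)=Q_{rs}(b_j,b_l)=\delta_{rj}\delta_{sl},\qquad Q_{rs}(b'_j,b'_l)=\delta_{sj}\delta_{rl}.$$
Now apply 1.2(1). The first line of 4.1(1) shows that $\|a_jb_l\|^2$ is $1$ for $(j,l)\in I$ and $0$ otherwise.

The three values of $\Xi$ come respectively from $P_{01}\wedge Q_{01}$, from $P_{02}\wedge Q_{20}$, and again from $P_{02}\wedge Q_{20}$.

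Only the terms $P_{00}\wedge P_{ll}$ with $l\ne0$ could contribute to $\|a_1a_2\|$ or $\|a_ja'_j\|$. In each case one of the two factors vanishes on both vectors. ∎

## 5. The pseudoeffective locus

We now combine the preceding sections and pass to cycles of the other dimensions. The notation is that of 2.1.

**Theorem 5.1.** *Suppose that $n\ge24$ and $2\le k\le gn-2$, or that $n\ge12$ and $k\in\{2,gn-2\}$. Then there is a rational invariant class $\zeta\in\bigwedge^{2k}\Lambda_{\mathbb Q}^n$ with the following properties for every $J\in\mathfrak H$.*

1. *On $A_J^n$ the class $\zeta$ is a rational polynomial in divisor classes, and it is strictly strongly positive.*
2. *If $A_J$ is isogenous to a power of an elliptic curve with complex multiplication, then $\zeta$ is big, and a positive multiple of it is the class of an effective cycle.*
3. *In every other case $\zeta$ is not pseudoeffective.*

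### 5.2. Proof of Theorem 5.1

We first treat twelve factors, keeping a margin that is uniform in $J$. We then add the remaining factors. The product polarization on a power $X$ of $A_J$ is denoted by $\theta_X$.

**5.2.1. Twelve factors.** Let $X=A_J^{12}$ and $k_0\in\{2,12g-2\}$. Let $\xi$ be the class of dimension $k_0$ from 4.1, and put $\omega=\theta_X^{12g-k_0}$. We claim that there is $\varepsilon_0>0$, independent of $J$, such that
$$\xi+\varepsilon\omega\notin\operatorname{Psef}_{k_0}(X)\qquad(0\le\varepsilon\le\varepsilon_0)\tag{1}$$
whenever $A_J$ is not of type (a).

By 2.2.1, such an $A_J$ is of type (b) or (c). In type (b), let $\alpha,\beta$ be unit weight vectors of distinct weights. In type (c), use the basis given there, and let $\alpha=\beta$ be its first vector. Take the vectors $a_j,b_j$ of 4.3.

By Lemma 4.3.1, the class $\xi$ has $L=-c$ and $M=0$. In type (c) it also has $M'=0$. So the left side of the relevant inequality in 3.2.3 is $c>0$, and the right side is zero.

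By unitary invariance, $H_\omega$ is a positive multiple of the standard hermitian form on $\bigwedge^2W$. The multiple is independent of $J$, since $\operatorname{Sp}(\Lambda_{\mathbb R})$ fixes $\omega$ and acts transitively on $\mathfrak H$. By 4.3, the two sides of each inequality at $\xi+\varepsilon\omega$ are therefore continuous functions of $\varepsilon\ge0$ that do not depend on $J$, $\alpha$ or $\beta$. The inequality still fails for small $\varepsilon$, and (1) follows.

**5.2.2. The remaining factors.** Write $A_J^n=X\times Y$, and let $d=g(n-12)$ be the dimension of $Y$. Under either hypothesis of the theorem,
$$k=k_0+j\quad\text{with}\quad k_0\in\{2,12g-2\}\quad\text{and}\quad 0\le j\le d.$$
For a rational number $\delta>0$ put
$$\zeta=\xi\times\theta_Y^{d-j}+\delta\,\theta_{X\times Y}^{gn-k}.$$
This class is rational and invariant. Its first term is strongly positive by 4.2.1, and its second term is strictly so. Together with 2.1, this proves part 1. Part 2 then follows from 1.1.2(2).

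The map $\eta\mapsto\operatorname{pr}_{X*}(\eta\cdot\operatorname{pr}_Y^*\theta_Y^j)$ preserves pseudoeffectivity. It sends $\zeta$ to
$$\deg(\theta_Y^d)\left(\xi+\delta\binom{gn-k}{d-j}\omega\right).$$
Choose $\delta$ with $\delta\binom{gn-k}{d-j}\le\varepsilon_0$. Then part 3 follows from 5.2.1(1). ∎

### 5.3. Consequences

The first corollary answers the Problem of section one.

**Corollary 5.3.1.** *Let $A$ be an abelian variety of dimension $g\ge1$. The following are equivalent.*

1. *$A$ is isogenous to a power of an elliptic curve with complex multiplication.*
2. *$\operatorname{Psef}_k(A^n)=\operatorname{Strong}_k(A^n)$ for all $n$ and $k$.*
3. *Equality holds on $A^{12}$ in dimension two, or in codimension two.*
4. *Equality holds for one pair $(n,k)$ with $n\ge24$ and $2\le k\le gn-2$.*

*Proof.* The first statement implies the second by 1.1.2, and the second implies the last two. After choosing a polarization, each of those implies the first by Theorem 5.1. ∎

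**Corollary 5.3.2.** *Let $\zeta$ be as in Theorem 5.1. The points of $\mathfrak H$ at which $\zeta$ is pseudoeffective are exactly those at which it is big, and they form a countable dense set. For $g=1$, $n=12$ and $k=2$, the class $\zeta\in H_4(E^{12},\mathbb Q)$ has an effective multiple if and only if $E$ has complex multiplication.*

*Proof.* The points of type (a) are countable. They exist because all rational symplectic spaces of dimension $2g$ are isomorphic. They are permuted by $\operatorname{Sp}(\Lambda_{\mathbb Q})$, which is dense in $\operatorname{Sp}(\Lambda_{\mathbb R})$, so they are dense. ∎

**Corollary 5.3.3.** *Let $Y$ be a smooth projective variety whose Albanese variety is nonzero and is not isogenous to a power of an elliptic curve with complex multiplication. Then some power of $Y$ carries a rational algebraic class of dimension two that contains a smooth closed strongly positive form and is not pseudoeffective.*

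*Proof.* Let $A$ be the Albanese variety. Sums of Albanese maps give a surjection $f:Y^r\to A^{12}$ for some $r$. Let $d$ be its relative dimension, and let $h$ be a Kähler form with rational class on $Y^r$. Let $\xi$ be the class of dimension two from 4.1, represented by its constant form.

The form $f^*\xi\wedge h^d$ is closed and strongly positive, and its class is rational and algebraic. Its push-forward is a positive multiple of $\xi$, which is not pseudoeffective by 5.2.1(1). ∎

**Remark 5.3.4.** We do not claim that the exponents $12$ and $24$ are optimal. We also do not determine the pseudoeffective cone in the cases where it differs from the strongly positive cone.

## References

Adiprasito, K. and Babaee, F., *Convexity of complements of tropical varieties, and approximations of currents*, Math. Ann. **373** (2019), 237–251.

Babaee, F. and Huh, J., *A tropical approach to a generalized Hodge conjecture for positive currents*, Duke Math. J. **166** (2017), 2749–2813.

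Birkenhake, C. and Lange, H., *Complex Abelian Varieties*, 2nd ed., Springer, Berlin, 2004.

Debarre, O., Ein, L., Lazarsfeld, R. and Voisin, C., *Pseudoeffective and nef classes on abelian varieties*, Compos. Math. **147** (2011), 1793–1827.

Deligne, P., *Hodge cycles on abelian varieties*, in Hodge Cycles, Motives, and Shimura Varieties, Lecture Notes in Math. 900, Springer, 1982, 9–100.

Demailly, J.-P., *Courants positifs extrémaux et conjecture de Hodge*, Invent. Math. **69** (1982), 347–374.

Dinh, T.-C. and Nguyên, V.-A., *The mixed Hodge–Riemann bilinear relations for compact Kähler manifolds*, Geom. Funct. Anal. **16** (2006), 838–849.

Gromov, M., *Convex sets and Kähler manifolds*, in Advances in Differential Geometry and Topology, World Scientific, 1990, 1–38.

Horodecki, P., *Separability criterion and inseparable mixed states with positive partial transposition*, Phys. Lett. A **232** (1997), 333–339.

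Huang, D., Huh, J., Michałek, M., Wang, B. and Wang, S., *Realizations of homology classes and projection areas*, preprint, 2025.

Lawson, H. B., *The stable homology of a flat torus*, Math. Scand. **36** (1975), 49–73.

Lockhart, J., Gühne, O. and Severini, S., *Entanglement properties of quantum grid states*, Phys. Rev. A **97** (2018), 062340.

Peres, A., *Separability criterion for density matrices*, Phys. Rev. Lett. **77** (1996), 1413–1415.

Weyl, H., *The Classical Groups*, Princeton Univ. Press, Princeton, 1939.
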